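\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cs}{C_{\rm sta}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathbf i}
\newcommand{\tO}{\widetilde O}

\title{A source transfer direct solver with almost linear storage and solve time for Helmholtz equations in 3D trapping media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
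We construct a direct solver for the three-dimensional Helmholtz equation in a piecewise smooth medium with obstacles. No assumption is made on the rays, so resonant cavities are allowed. Let $k$ be the wavenumber and $N=k^3$. For every $\eps>0$, a randomized setup costs $O(N^{4/3+\eps})$ bit operations, the memory is $O(N^{1+\eps})$ bits, and each source is then solved in $O(N^{1+\eps})$ bit operations. Classical nested dissection has the exponents $2$, $4/3$ and $4/3$. With high probability, the error is below any prescribed power of $1/k$ whenever the solution operator is bounded by a prescribed power of $k$. The method transfers the sources to a skeleton carrying about $D=k^2$ unknowns. The skeleton system is solved in about $D^{3/2}$ operations by adding a tiny source that makes the binary expansion of its solution terminate. The result is asymptotic, and its constants are large.
\end{abstract}

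\section{Introduction}

We study time-harmonic waves in an inhomogeneous medium outside a sound-soft obstacle:
\begin{align}
\Delta u+k^2n(x)u=f\quad&\text{in }\Omega\setminus\Gamma_T,\label{pde}\\
u=0\ \text{ on }\Gamma_D,\qquad [u]=[\pa_\nu u]=0\quad&\text{on }\Gamma_T,\label{bc}\\
r(\pa_ru-\ii ku)\to0\quad&\text{as }r=|x|\to\infty.\label{src}
\end{align}
Here $\Omega\subset\R^3$ is an open set with compact complement and $C^\infty$ boundary $\Gamma_D$. The interface $\Gamma_T\subset\Omega$ is a compact $C^\infty$ surface without boundary, across which $n>0$ may jump. Both surfaces may be empty or disconnected, and $\Omega$ may have bounded components. At least $N=k^3$ numbers, up to a constant, are needed to describe the sources and solutions. Inverse scattering and seismic imaging require solutions for many sources in one medium. One therefore wants a representation of the solution operator whose size and cost of application are close to $N$.

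Nested dissection \cite{George} works in every medium. On a grid with $N$ points it takes $O(N^2)$ operations to factorize, and $O(N^{4/3})$ storage and operations per source. The bound $9/4$ for the matrix multiplication exponent \cite{omega} lowers the first exponent to $3/2+\eps$ and leaves the other two unchanged. Low-rank compression is obstructed by the growth of the ranks with $k$ \cite{EZ}. Butterfly compression is quasi-linear in experiments, and its analysis assumes bounds on the ranks \cite{LGCL}.

A second approach uses perfectly matched layers (PML) to pass waves between subdomains. It includes the sweeping preconditioner \cite{EY}, the source transfer method of Chen and Xiang \cite{CX}, and the pure source transfer method of Du and Wu \cite{DW}. Bai, Du and Wu \cite{BDW} proved wavenumber-explicit convergence of the last method in three-dimensional free space, for a fixed number of subdomains. The stability of the underlying PML problem is studied in \cite{AGS,WD}. For smooth nontrapping media and a fixed decomposition, Schwarz methods with PML are analyzed in \cite{GGGLS}. In three dimensions, sweeping is observed to need about $N^{4/3}$ operations for the setup and $N\log N$ per source, provided that there are no large cavities \cite{PELY}. The reason for this proviso is that a trapped wave returns to the same subdomain many times.

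In this paper we prove that these observed exponents can be attained with arbitrary trapping. Theorem~\ref{main} gives, for every $\eps>0$,
\[
\text{setup }O(N^{4/3+\eps}),\qquad\text{memory }O(N^{1+\eps}),\qquad\text{cost per source }O(N^{1+\eps}).
\]
The last exponent is optimal up to $\eps$. We count bit operations, so rounding errors are included. The only condition on a large wavenumber is a polynomial bound on the solution operator. For a wide class of scatterers, including the most strongly trapping ones, such a bound holds outside a set of wavenumbers of arbitrarily small measure \cite{LSW}.

We now describe the two ideas of the method. For a cutoff function $\chi$,
\begin{equation}\label{transfer}
(\Delta+k^2n)(\chi u)=\chi f+\Psi,\qquad \Psi=2\nabla\chi\cdot\nabla u+u\Delta\chi .
\end{equation}
The methods of \cite{CX,DW,BDW} compute transferred sources of the form $\Psi$ one after another. We take all of them as unknowns and determine them by least squares, as in methods of fundamental solutions \cite{BB}. They lie in thin shells, so there are only $D\approx k^2$ unknowns. A small subdomain has an explicit Hadamard parametrix, and the butterfly algorithm \cite{CDY} multiplies by the least squares matrix in about $D$ operations. Hadamard's parametrix and the butterfly algorithm were combined earlier in \cite{LSBQ}.

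The least squares system is badly conditioned, and we can spend only $k^3\approx D^{3/2}$ operations on it. Modulo a prime, Eberly et al.\ \cite{EGGSV} apply the inverse of a sparse matrix at this cost after preprocessing, but recovering a rational solution takes about $D$ such applications. Kelner \cite{Kelner} recently obtained real approximate solutions in about $D^2$ bit operations. He perturbs and scales the matrix to an integer matrix $K$ congruent to the identity, and applies Dixon's lifting \cite{Dixon}. Each digit of the $2$-adic expansion of $K^{-1}b$ then costs one multiplication by $K$, and about $D$ digits determine the solution. We use the same perturbation. We then construct a structured matrix $V$ such that, for each $b$, one can quickly find $z$ with
\[
K^{-1}\big(b-2^{-t}Vz\big)\in2^{-t}\Z^D,\qquad |Vz|\le2^{t/4},\qquad t\approx\sqrt D .
\]
The added source is negligible, and the modified solution has only about $\sqrt D$ digits.

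Section~\ref{sec2} derives the skeleton problem and its error estimates. Section~\ref{sec3} constructs the algebraic solver, and Section~\ref{sec4} proves the main theorem. A lemma on lattice reduction is proved in the Appendix.

\section*{Notation and conventions}

Let $B_l=(-l,l)^3$ and $\Gamma=\Gamma_D\cup\Gamma_T$. Let $\Omega_1,\dots,\Omega_J$ be the components of $\Omega\setminus\Gamma_T$, with $\Omega_1$ unbounded. We assume that $n=n_j$ in $\Omega_j$, where $n_j\in C^\infty(\R^3)$ is positive, and we put $\cL_j=\Delta+k^2n_j$. The surface $\Gamma$ and the supports of the $n_j-1$ lie in $B_{1/2}$. The medium does not depend on $k$.

Fix an integer $M\ge1$. Our stability assumption is that \eqref{pde}--\eqref{src} is uniquely solvable for each $f\in L^2(\Omega)$ supported in $B_3$, with
\begin{equation}\tag{H1}\label{H1}
\|u\|_{L^2(\Omega\cap B_3)}\le\cs\|f\|_{L^2(\Omega)},\qquad 1\le\cs\le k^M .
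\end{equation}
The sources given to the solver may oscillate on the scale of the wavelength:
\begin{equation}\tag{H2}\label{H2}
f\in C_c^q(B_{1/2}),\qquad|\pa^\alpha f|\le k^{|\alpha|}\quad\text{for }|\alpha|\le q .
\end{equation}
After a cutoff and a scaling, this covers incident plane waves.

Costs are bit operations on a random access machine, with fast integer multiplication. We fix finitely many smooth charts $[0,1]^2\to\Gamma$ that cover $\Gamma$. We assume that $k$, $f$, the $n_j$, the charts and the distances to the $\Omega_j$ can be evaluated to $O(\log k)$ bits in time polynomial in $\log k$. Derivatives of the $n_j$ and of the charts are obtained from difference quotients.

The method has two fixed integer parameters, an even $m\ge4$ and $p\ge4$. The letter $c$ denotes an \emph{absolute} exponent, which may change from line to line and does not depend on $m$ or $p$. Constants written $C$, or hidden in $\ls$ and $O(\cdot)$, may depend on $m$, $p$, $M$ and the medium, but not on $k$ or $f$. The symbol $\tO$ also hides logarithmic factors. Vectors carry the Euclidean norm $|\cdot|$ and matrices the spectral norm $\|\cdot\|$, unless a subscript says otherwise. We always take $k$ sufficiently large.

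\section{Source transfer to the skeleton}\label{sec2}

We use the three length scales
\[
H=\la^{-1},\qquad\de=\la^{-m-1},\qquad h=\la^{-m-2},\qquad\text{where }\la=\lceil k^{1/m}\rceil .
\]
Thus $k\de\le\la^{-1}=h/\de$ and $h^{-1}\ls k^2$. Every fixed power of $\log k$ is $O(\la)$. A \emph{grid point} is a point of $h\Z^3$.

\subsection{The local fundamental solutions}

The next lemma is Hadamard's classical construction in the form that we need.

\begin{lemma}\label{had}
For each $j$ there are $r_0>0$, independent of $k$, and a kernel $G_j=e^{\ii k\phi}a$ with real $\phi$, defined for $0<|x-y|<r_0$, such that the following hold.
\begin{enumerate}
\item[(i)] $G_j(x,y)=G_j(y,x)$, and $\cL_jG_j(\cdot,y)$ is the Dirac mass at $y$ plus a function of size $O(k^{-p})$.
\item[(ii)] The functions $r^{-1}\phi(x,x+r\omega)$ and $r\,a(x,x+r\omega)$ are smooth in $x$, $r\in[0,r_0)$ and $\omega\in S^2$, with bounds independent of $k$. In particular,
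\begin{equation}\label{symb}
|\pa^\alpha_{x,y}\phi|\ls|x-y|^{1-|\alpha|},\qquad|\pa^\alpha_{x,y}a|\ls|x-y|^{-1-|\alpha|}.
\end{equation}
\item[(iii)] For $r\ls H$, the functions in (ii) can be evaluated to any fixed accuracy $k^{-C}$ in time polynomial in $\log k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $n=n_j$. Let $\phi$ be the distance in the metric $\mathsf g=n\,dx^2$ and let $\Phi=\phi^2$. Near the diagonal $\Phi$ is smooth, $\Phi=n(y)|x-y|^2+O(|x-y|^3)$ and $|\nabla\Phi|^2=4n(x)\Phi$. Derivatives act on $x$. Put $E_0(t)=-e^{\ii k\sqrt t}/(4\pi\sqrt t)$, $E_{-1}=E_0'$ and $E_{-2}=E_0''$. The identity
\begin{equation}\label{rec}
4tE_{i-2}+(6-4i)E_{i-1}+k^2E_i=0
\end{equation}
holds for $i=0$ and defines $E_i$ for $i\ge1$. We find $E_1=\ii e^{\ii k\sqrt t}/(2\pi k)$. By induction, for $i\ge1$ we have $E_i'=E_{i-1}$, and $k^ie^{-\ii k\sqrt t}E_i$ is a polynomial in $\sqrt t$ and $1/k$.

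The nonnegative operator $-n^{-5/4}\Delta\,n^{1/4}$ equals $-\Delta_{\mathsf g}+\mathsf V$ for a smooth real function $\mathsf V$. Its heat coefficients $u_i(x,y)$ are the smooth solutions near the diagonal of
\[
2\mathsf g(\nabla_{\mathsf g}\Phi,\nabla_{\mathsf g}u_i)+(\Delta_{\mathsf g}\Phi+4i-6)u_i=4(\Delta_{\mathsf g}-\mathsf V)u_{i-1},
\]
with $u_{-1}=0$ and $u_0(y,y)=1$. They are symmetric in $x$ and $y$ \cite{Moretti}. Hence the functions $a_i=(-4)^{-i}(n(x)n(y))^{1/4}u_i$ are symmetric, and
\begin{equation}\label{transport}
2\nabla\Phi\cdot\nabla a_i+\big(\Delta\Phi+(4i-6)n\big)a_i=-\Delta a_{i-1}.
\end{equation}
Set $G_j=\sum_{i=0}^pa_iE_i(\Phi)$. For $x\ne y$, \eqref{rec} and \eqref{transport} give
\[
\cL_j\big(a_iE_i(\Phi)\big)=E_i(\Phi)\Delta a_i-E_{i-1}(\Phi)\Delta a_{i-1}.
\]
So $\cL_jG_j=E_p(\Phi)\Delta a_p=O(k^{-p})$ there. Property (ii) follows from the form of $G_j$. Its leading singularity is $-1/(4\pi|x-y|)$, and Green's formula gives (i).

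For (iii), expand $\Phi$ and $a_i$ in powers of $x-y$. In the eikonal equation, the term of $\Phi$ of degree $l\ge3$ has the factor $4n(y)(l-1)$. In \eqref{transport}, the term of $a_i$ of degree $l$ has the factor $4n(y)(l+i)$. Starting from $a_0(y,y)=n(y)^{1/2}$, all terms are therefore computed recursively from derivatives of $n$ at $y$. Since $H\le k^{-1/m}$, a fixed degree suffices.
\end{proof}

We shall use two elementary estimates. Suppose that $|\pa^\alpha F|\le A\de^{-p}$ for $|\alpha|=p$. If $F\in C_c^p(B_2)$, the Poisson summation formula gives
\begin{equation}\label{trap}
\Big|\int F\,dy-h^3\sum_{y\in h\Z^3}F(y)\Big|\ls A\la^{-p}.
\end{equation}
Next, interpolate $F$ on a block of $p$ consecutive grid points in each direction. By Taylor's formula, the derivatives of order $i\le2$ of the error are $O(h^{-i}A\la^{-p})$ within distance $O(h)$ of the block. So on a cube or square made of at least $p$ grid steps in each direction,
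\begin{equation}\label{samp}
\|F\|_{C^2}\ls h^{-2}\Big(\max_{\rm grid}|F|+A\la^{-p}\Big).
\end{equation}

\subsection{The skeleton problem}

A \emph{cell} is a closed cube of the lattice $\de\Z^3$. For a union $P$ of cells, $P^t$ denotes its closed $t\de$-neighborhood in the maximum norm. Choose a family $\mathcal C_j$ that contains every cell whose center is within $2\de$ of $\Omega_j$, and no cell whose center is farther than $3\de$ from $\Omega_j$.

Divide $\overline B_1$ into cubes $Q$ of side $H$. The cells of $\mathcal C_j$ in one cube $Q$ form a \emph{patch of type $j$}, with kernel $G_P=G_j$. We add the exterior patch $P_\infty=\R^3\setminus B_1$. It has type $1$ and kernel $-e^{\ii k|x-y|}/(4\pi|x-y|)$. There are $O(\la^3)$ patches.

Let $\{\psi_\tau\}$ be a smooth partition of unity indexed by the cells, obtained by scaling and translating one explicit function. We take $\psi_\tau$ supported in the open cube of side $2\de$ concentric with $\tau$. Put $\psi_P=\sum_{\tau\subset P}\psi_\tau$ and $\chi_P=\psi_{P^3}$. The $\psi_P$ of type $j$ sum to one near $\overline\Omega_j$. The function $\chi_P$ equals one near $P^2$ and is supported in $P^4$.

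Let $Y_P$ be the set of grid points in $P^4\setminus P^2$. Given a vector $g=(g_{P,y})$ of source strengths, define on $P^1$
\begin{equation}\label{ansatz}
v_P(x)=w_P(x)+\sum_{y\in Y_P}G_P(x,y)g_{P,y},\qquad w_P(x)=\int G_P(x,y)\chi_P(y)f(y)\,dy .
\end{equation}
Note that $w_{P_\infty}=0$. We impose two kinds of conditions.
\begin{enumerate}
\item[(a)] For distinct patches of the same type, $v_P=v_{P'}$ at the grid points of $P^1\cap(P')^1$.
\item[(b)] Let $x\in\Gamma$ be the image of a point of $h\Z^2$ under a chart. For each $\Omega_j$ adjacent to $x$, choose a cell of $\mathcal C_j$ within distance $h$ of $x$, and let $P$ be its patch. Interpolate $v_P$ on a block of $p^3$ grid points of this cell within distance $O(h)$ of $x$. The interpolants must satisfy \eqref{bc} at $x$.
\end{enumerate}
These conditions form a rectangular linear system, the \emph{skeleton problem}
\begin{equation}\label{skel}
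Wg+b=0 .
\end{equation}
Only $b$ depends on $f$. The system uses the values of $v_P$ on a set $X_P$ of grid points. Both $X_P$ and $Y_P$ lie within $O(\de)$ of $\Gamma\cup\pa Q$, where $Q=B_1$ for the exterior patch. Hence $W$ has $O(\la^ck^2)$ rows and columns, and $\|W\|+|b|\ls k^c$.

\subsection{Convergence analysis}

In this subsection we assume \eqref{H1} and \eqref{H2} with $q=p+2$.

\begin{lemma}\label{cons}
There is a vector $g^*$ with $|g^*|\ls k^c\cs$ and $|Wg^*+b|\ls k^c\la^{-p}\cs$.
\end{lemma}

\begin{proof}
After the dilation $x\mapsto kx$, the coefficients and the surfaces are smooth uniformly in $k$. The local regularity estimates for interior, Dirichlet and transmission problems \cite[Chapter 4]{McLean} bound the piecewise $H^{p+4}$ norm of the solution on a unit ball. The bound is in terms of its $L^2$ norm and the $H^{p+2}$ norm of the source on the doubled ball. By Sobolev's inequality,
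\[
|\pa^\alpha u|\ls k^{c+|\alpha|}\cs\quad\text{in }\Omega_j\cap B_2,\qquad|\alpha|\le p+2 .
\]
Extend $u|_{\Omega_j}$ across $\Gamma$, by a reflection of order $p+2$, to a $C^{p+2}$ function $u_j$ with the same bounds. The $C^p$ function $\cL_ju_j-f$ vanishes in $\Omega_j$. By Taylor's formula it is $O(k^c(k\de)^p\cs)$ on $P^4$, for each patch $P$ of type $j$.

Let $\Psi_P=2\nabla\chi_P\cdot\nabla u_j+u_j\Delta\chi_P$ be the transferred source. It is supported in $P^4\setminus P^2$. For $x\in P^1$, test $\cL_jG_j(\cdot,x)$ with $\chi_Pu_j$. By Lemma~\ref{had}(i) and \eqref{transfer},
\[
u_j(x)=w_P(x)+\int G_P(x,y)\Psi_P(y)\,dy+O(k^c\la^{-p}\cs).
\]
For $P_\infty$ this holds with no error term, because $\chi_Pu$ is outgoing. In the integral we have $|x-y|\ge\de$, so the derivatives of order $p$ of the integrand are $O(k^c\de^{-p}\cs)$. Put $g^*_{P,y}=h^3\Psi_P(y)$. By \eqref{trap}, $v_P=u_j+O(k^c\la^{-p}\cs)$ on $P^1$. The functions $u_j$ satisfy (a) exactly, and (b) up to the interpolation error. The lemma follows.
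\end{proof}

\begin{lemma}\label{stab}
For every $g$ and every patch $P$ of type $j$,
\[
\|u-v_P\|_{L^\infty(P\cap\Omega_j\cap B_1)}\ls k^c\cs\,\varrho,\qquad\varrho:=|Wg+b|+\la^{-p}(1+|g|).
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{had}, with the substitution $y=x+r\omega$ in $w_P$. On $P^1$ it gives
\begin{equation}\label{vP}
|\cL_jv_P-f|\ls k^c\varrho,\qquad|\pa^\alpha v_P|\ls k^c\de^{-|\alpha|}(1+|g|)\quad(|\alpha|\le p+1).
\end{equation}
By (a) and \eqref{samp}, $\|v_P-v_{P'}\|_{C^2}\ls k^c\varrho$ on each cell in $P^1\cap(P')^1$, when $P$ and $P'$ have the same type. Let $v=\sum\psi_{P'}v_{P'}$ on $\overline\Omega_j$, the sum being over the patches of type $j$. In the interior of $P^1$ we have $v-v_P=\sum\psi_{P'}(v_{P'}-v_P)$, which is $O(k^c\varrho)$ in $C^2$. Consequently $|\cL_jv-f|\ls k^c\varrho$ in $\Omega_j$. Outside $B_2$ the function $v$ is an exact outgoing solution.

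Let $F$ be the trace of $v$ on $\Gamma_D$, or one of its two jumps on $\Gamma_T$. By (b), $|F|\ls k^c\varrho$ at the sample points. By \eqref{vP}, its derivatives of order $p$ in a chart are $O(k^c\de^{-p}(1+|g|))$. So \eqref{samp} yields $\|F\|_{C^2}\ls k^c\varrho$. The trace theorem gives a function $w$, supported in $B_1$, with the same trace and jumps as $v$ and with piecewise $H^2$ norm $O(k^c\varrho)$.

Now $v-u-w$ solves \eqref{pde}--\eqref{src} with a source supported in $\overline B_2$ whose $L^2$ norm is $O(k^c\varrho)$. By \eqref{H1} and elliptic regularity, its piecewise $H^2$ norm in $B_2$ is $O(k^c\cs\varrho)$. Sobolev's inequality completes the proof.
\end{proof}

\subsection{Source transfer cube by cube}

We next show that the sums in \eqref{ansatz} can be evaluated quickly. The argument is the butterfly algorithm \cite{CDY} with radix $\la$, which keeps the number of levels bounded. For $r$ a power of $\la^{-1}$, an \emph{$r$-cube} is a half-open cube of the lattice $r\Z^3$.

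\begin{lemma}\label{fly}
Let $\gamma\in\{2,3\}$, and let $X,Y$ be sets of grid points in $P^4\cap B_2$. Suppose that for $\de\le\rho\le r\le1$, each $r$-cube contains $O((r/\rho)^\gamma)$ $\rho$-cubes that meet $X\cup Y$. Consider the matrix $(G_P(x,y))_{x\in X,y\in Y}$, with the entry zero when $x=y$. Up to an entrywise error $O(k\la^{-p})$, it is a sum of $O(1)$ products of $O(1)$ sparse matrices. These have $O(\la^ck^\gamma)$ nonzero entries of $O(\log k)$ bits, and are computed in $O(\la^ck^\gamma)$ bit operations.
\end{lemma}

\begin{proof}
We have $|X|+|Y|\ls\la^ck^\gamma$. Call two $r$-cubes neighbors if their closures meet. If the $\la^{1-m}$-cubes of $x$ and $y$ are neighbors, store the entry directly. There are $O(\la^9)$ such entries in each row. Otherwise assign $(x,y)$ to the largest $r\le1$ for which the $r$-cubes $A_0\ni x$ and $A_0'\ni y$ are not neighbors. Each $A_0$ has $O(\la^3)$ partners $A_0'$, and $r\le H$ unless $P=P_\infty$.

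Fix such a pair. Let $A\subset A_0$ be a $\rho$-cube with center $x_A$, and let $A'\subset A_0'$ be a $\sigma$-cube, where $\sigma\le r/\la$ and $k\rho\sigma\le r/\la$. For $x\in A$, $y\in A'$ and $|\alpha|\ge1$, \eqref{symb} gives
\[
k\,\big|\pa_y^\alpha\big(\phi(x,y)-\phi(x_A,y)\big)\big|\ls k\rho\,r^{-|\alpha|}\le(\la\sigma)^{-|\alpha|}.
\]
So the derivatives of order $p$ of $y\mapsto e^{-\ii k\phi(x_A,y)}G_P(x,y)$ are $O(r^{-1}(\la\sigma)^{-p})$. Interpolating at $p^3$ equispaced nodes $y_i\in A'$, with Lagrange polynomials $\ell_i$, we get
\begin{equation}\label{move}
G_P(x,y)=\sum_iG_P(x,y_i)\,e^{\ii k(\phi(x_A,y)-\phi(x_A,y_i))}\ell_i(y)+O(k\la^{-p}).
\end{equation}
For observers in $A$, this transfers all sources in $A'$ to the nodes. It increases their $\ell^1$ norm by at most a constant factor.

Apply \eqref{move} with $\rho=r\la^{-1-l}$ and $\sigma=\la^{l-m}$ for $l=0,1,\dots$, until $\sigma=r/\la$. Use only cubes $A$ meeting $X$ and cubes $A'$ meeting $Y$. At $l=0$ transfer the original sources. At later levels, the pair $(A,A')$ receives the nodal sources of the pairs formed by the parent of $A$ and the children of $A'$. After the last level, evaluate the fields of the nodal sources directly.

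There are at most $m$ values of $r$ and at most $m$ levels. For given $r$ and $l$, the total number of pairs $(A,A')$ is
\[
O\big(r^{-\gamma}\la^3(r/\rho)^\gamma(r/\sigma)^\gamma\big)=O(\la^ck^\gamma).
\]
Each pair, and each point of $X\cup Y$, accounts for $O(\la^c)$ entries. The entries are $O(k^c)$ and the products have bounded length, so rounding to $O(\log k)$ bits preserves the error bound.
\end{proof}

\begin{lemma}\label{vol}
Under \eqref{H2} with $q=p+2$, the values of the functions $w_P$, $P\ne P_\infty$, at all grid points of $P^1$ can be computed with error $O(k^c\la^{-p})$ in $O(\la^ck^3)$ bit operations.
\end{lemma}

\begin{proof}
Let $\vartheta\in C_c^\infty(-1,1)$ equal one near zero, and split the integral with $\vartheta(|x-y|/\de)$. In the inner part put $y=x+\de r\omega$. By Lemma~\ref{had}(ii) and $k\de\le1$, the integrand has bounded derivatives up to order $p$ in $r$ and the two polar angles. A composite rule of order $p$ with $O(\la^3)$ nodes has error $O(\la^{-p})$. For the outer part use \eqref{trap}. The resulting sum differs by $O(\la^3)$ terms from a sum covered by Lemma~\ref{fly} with $\gamma=3$.
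\end{proof}

\section{Source transfer digit by digit}\label{sec3}

This section is algebraic, and it shares only the parameter $m$ with Section~\ref{sec2}. Fix an integer $C_0\ge1$, on which constants may depend. Let $A$ be a symmetric integer matrix of large order $D$ such that
\begin{equation}\tag{H3}\label{H3}
\begin{gathered}
I\le A\le D^{C_0}I,\ \text{ and $A$ can be applied to an integer vector}\\
\text{with $O(\log D)$-bit entries in $\tO(D)$ bit operations.}
\end{gathered}
\end{equation}
By appending an identity block, we may assume that $D=\ka^m$ with $\ka$ a power of two. Put $s=\sqrt D$. Logarithmic factors are $O(\ka)$.

\subsection{The perturbed system}

Choose $\alpha_2,\dots,\alpha_{2D}$ and $d_1,\dots,d_D$ independently and uniformly from $\{1,\dots,D^5\}$. Set $S=D^{2C_0+7}$ and
\[
K=I+2\big(SA+(\alpha_{i+j})_{i,j}+\operatorname{diag}(d_i)\big).
\]
Then $K$ is symmetric and $\|K/(2S)-A\|\le2D^{-2C_0-1}$. Hence, for a fixed integer $C_1$,
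\begin{equation}\label{K}
K\ge I,\qquad\|K\|\le\|K\|_\infty\le D^{C_1},\qquad\|2SK^{-1}-A^{-1}\|\le4D^{-2C_0-1}.
\end{equation}
The Hankel term is a convolution, so $K$ can also be applied in $\tO(D)$ bit operations. Put
\[
L=C_1D\log_2D,\qquad\Theta=\det K\le2^L,\qquad\cG=\Z^D/K\Z^D .
\]
The group $\cG$ has odd order $\Theta$. Two integer sources have the same class in $\cG$ exactly when their solutions differ by an integer vector.

\begin{lemma}[\cite{Dixon,Kelner}]\label{lift}
Given $b$ modulo $2^t$, one can compute $K^{-1}b$ modulo $2^t$ in $\tO(Dt)$ bit operations. The digits are produced in order, with $\tO(D)$ bits of working memory.
\end{lemma}

\begin{proof}
Write $b\equiv\sum_{i<t}2^ib_i$ with $b_i\in\{0,1\}^D$. Put $r_0=0$, $x_i=(b_i+r_i)\bmod2$ and $r_{i+1}=(b_i+r_i-Kx_i)/2$. Since $K\equiv I\pmod2$, the $r_i$ are integer vectors, and $|r_i|_\infty\le1+\|K\|_\infty$. Summation gives $K\sum_{i<t}2^ix_i\equiv b\pmod{2^t}$.
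\end{proof}

In the next proof, large primes are controlled through the prime factors of a minor, an idea also used in \cite{NW}.

\begin{lemma}\label{cyc}
The group $\cG$ is cyclic with probability at least $2/3$.
\end{lemma}

\begin{proof}
We must show that the kernel of $K$ modulo each odd prime $\ell$ has dimension at most one.

Let $\ell\le D^4/10$. Fix $x\not\equiv0\pmod\ell$, with last nonzero entry $x_j$. The $i$th equation of $Kx\equiv0$ determines $\alpha_{i+j}$ modulo $\ell$ from the $d$'s and the earlier $\alpha$'s. So the expected number of nonzero kernel vectors is at most $\ell^D(\ell^{-1}+D^{-5})^D\le e^{1/10}$. The probability of failure at one of these primes is at most
\[
e^{1/10}\sum_{\ell=3,5,7,9,\dots}\frac1{\ell^2-1}=\frac{e^{1/10}}4<0.3 .
\]

Suppose that failure occurs at $\ell>D^4/10$. Choose a kernel vector $x$ and an index $i$ with $x_i\not\equiv0$. Then $\ell$ divides the principal minor obtained by deleting row and column $i$. This minor lies in $[1,2^L]$ and does not depend on $d_i$. For $t\not\equiv0$, multiplication by $x^T$ shows that the kernel of $K+te_ie_i^T$ is $\{y\in\ker K:y_i\equiv0\}$. So $d_i$ lies in the unique class modulo $\ell$ that minimizes the rank. Condition on all variables except $d_i$, and sum over $i$ and over the at most $L$ prime factors of the minor. The probability is at most $DL\cdot11D^{-4}=o(1)$.
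\end{proof}

From now on $\cG$ is assumed cyclic. We use the following observation twice.
\begin{itemize}
\item[(U)] Let $\varphi$ be a homomorphism from $\Z^n$ onto a finite group, such that each element has a preimage of maximum norm at most $\rho$. If $z$ is uniform in $\{1,\dots,R\}^n$, then $\varphi(z)$ is within total variation distance $n\rho/R$ of the uniform distribution.
\end{itemize}
Indeed, the law of $\varphi(z)$ is within $n\rho/R$ of each of its translates, and the uniform law is the average of these translates.

\begin{lemma}\label{gen}
With probability $1-o(1)$, using $\tO(D^2)$ bit operations and $\tO(D)$ memory, one finds $\Theta$, a generator $w\in\Z^D$ of $\cG$ with $O(\log D)$-bit entries, and the integer $a=\Theta\,w^TK^{-1}w$. This integer is invertible modulo $\Theta$, and
\begin{equation}\label{pi}
\pi(b)=a^{-1}\big(\Theta\,b^TK^{-1}w\big)\bmod\Theta
\end{equation}
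is an isomorphism $\cG\to\Z/\Theta\Z$ with $\pi(w)=1$.
\end{lemma}

\begin{proof}
The order of $w$ in $\cG$ is the least common denominator of $K^{-1}w$. If $w$ is a generator, the homomorphism $b\mapsto\Theta\,b^TK^{-1}w$ from $\cG$ to $\Z/\Theta\Z$ is therefore onto, hence bijective. It sends $w$ to a unit, so $w^TK^{-1}w$ has denominator exactly $\Theta$. For any other $w$ the denominator is smaller.

Draw $\lceil\log^2D\rceil$ vectors uniformly from $\{1,\dots,D^{C_1+2}\}^D$. Each class has a representative $b-K\lfloor K^{-1}b\rfloor$ of maximum norm at most $D^{C_1}$. The proportion of generators is $\gtrsim1/\log L$, by the standard lower bound for Euler's function. By (U), one of our vectors is a generator with probability $1-o(1)$. For each vector, compute $w^TK^{-1}w$ modulo $2^{4L}$ by Lemma~\ref{lift}, accumulating the inner product digit by digit. Rational reconstruction \cite[Section 5.10 and Chapter 11]{GG} recovers the fraction in $\tO(L)$ operations. Keep a vector with the largest denominator.
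\end{proof}

\subsection{Structured sources}

We look for $s$ sources whose combinations, with coefficients of about $s$ bits, represent every class. As the columns of a general dense matrix they would be too costly to apply, so we build them from polynomial evaluation.

For a lattice $\Lambda$ of rank $n$, let $\mu(\Lambda)$ be the least radius of a closed ball about zero containing $n$ independent vectors of $\Lambda$. Let $\langle x\rangle$ be the distance from a vector $x$ to the integer vectors in the maximum norm. For $g\in(\Z/\Theta\Z)^n$ with $g_1=1$, put $\Lambda(g)=\{z\in\Z^n:g\cdot z\equiv0\}$. Its dual lattice is $\Z^n+\Z g/\Theta$. By the transference theorem \cite{Ban}, $\mu(\Lambda)$ times the length of a shortest nonzero dual vector is at most $n$. So for $\eta\le1$,
\begin{equation}\label{dual}
\langle rg/\Theta\rangle\ge\eta\ \text{ for all }r\not\equiv0\pmod\Theta\quad\Longrightarrow\quad\mu(\Lambda(g))\le n/\eta .
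\end{equation}

\begin{lemma}\label{V}
There is a random $D\times s$ integer matrix $V$, with first column $w$ and entries of $O(\ka s\log D)$ bits, such that the following hold.
\begin{enumerate}
\item[(i)] Generating and storing $V$ in factored form costs $O(\ka^cD^{3/2})$. So does applying $V$ or $V^T$ to a vector with entries of $O(\ka s\log D)$ bits.
\item[(ii)] Let $g_i=\pi(Ve_i)$ and $\Lambda_n=\Lambda(g_1,\dots,g_n)$. With probability $1-o(1)$, we have $\mu(\Lambda_n)\le3n2^{4L/n}$ for all $2\le n\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
F=(4\ka)!,\qquad T=2^{2^{m+1}L/s},\qquad T_i=(FT)^{2^i}/F,\qquad T_*=FT_m,\qquad\eta=T_*^{-\ka-3}.
\]
Then $\log(1/\eta)=O(\ka s\log D)$. Identify $\R^D$ with the polynomials in $m$ variables of degree less than $\ka$ in each variable. Let $E$ be the matrix that evaluates them on $\mathcal I^m$, where $\mathcal I=\{1,\dots,4\ka\}$. Divide $\mathcal I^m$ into $s$ groups of equal size. Let $U$ be the $4^mD\times s$ matrix whose row $x$ has a single nonzero entry, in the column of the group of $x$. These entries are independent and uniform in $\{1,\dots,T\}$. Let $V_1$ be an $(s+1)\times s$ matrix with first column $e_1$, whose other entries are independent and uniform in $\{1,\dots,\eta^{-2}\}$. Define
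\[
V_0=[\,w,\ E^TU\,],\qquad V=V_0V_1 .
\]
Since $E$ is a Kronecker product, applying $V$ or $V^T$ takes $O(\ka D)$ integer operations. This proves (i). We prove (ii) in three steps.

\emph{Step 1.} Call a vector $(T',\eta')$-rational if it is within $\eta'$, in the maximum norm, of a rational vector with common denominator at most $T'$. Let $1\le i\le m$, and let $\theta$ be a polynomial in $i$ variables of degree less than $\ka$ in each. Suppose that at most a fraction $2^{-i}$ of its values on $\mathcal I^i$ fail to be $(T,\eta)$-rational. We claim that its coefficient vector is $(T_i,F^i\eta)$-rational.

Regard $\theta$ as a polynomial in the last variable, with values in the coefficient vectors for the other variables. There are $2\ka$ points $x\in\mathcal I$ at which $\theta(x)$ is within $F^{i-1}\eta$ of a vector $\rho_x$ with denominator $q_x\le T_{i-1}$. For $i=1$ this is the hypothesis. For $i>1$ it follows from Markov's inequality and induction.

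Let $X$ consist of $\ka$ of these points, and let $\rho_X$ interpolate the $\rho_x$ on $X$. The denominators of the Lagrange polynomials divide $F$. The map from values to coefficients has maximum norm at most $\ka(4\ka+1)^{\ka-1}\le F$. So the coefficients of $\rho_X$ are within $F^i\eta$ of those of $\theta$, and their denominator divides $F\operatorname{lcm}_{x\in X}q_x$. All the $\rho_X$ have the common denominator $F\prod q_x\le FT_{i-1}^{2\ka}$. Since $2F^{i+1}T_{i-1}^{2\ka}\eta<1$, they coincide.

Let $q$ be the least denominator of this common polynomial. For a given prime, let $X$ consist of the $\ka$ points at which its exponent in $q_x$ is smallest. The exponent in $\operatorname{lcm}_{x\in X}q_x$ is then at most $1/\ka$ times the exponent in $\prod q_x$. Hence $q\le F(\prod q_x)^{1/\ka}\le FT_{i-1}^2=T_i$, which proves the claim.

\emph{Step 2.} Let $\xi\in\Z^D$ satisfy $\xi_i\equiv\pi(e_i)$, and put $g^0=V_0^T\xi$. Then $K\xi\equiv0$ and $g^0_1=w\cdot\xi\equiv1\pmod\Theta$. Fix $r\not\equiv0$ and let $\theta=r\xi/\Theta$, so that $K\theta\in\Z^D$.

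Suppose first that $\theta$ is $(T_*,T_*\eta)$-rational. Then $q\theta=z+e$ with $q\le T_*$, $z\in\Z^D$ and $|e|_\infty\le T_*^2\eta<D^{-C_1}$. The integer vector $Ke$ has maximum norm less than one, so $e=0$. Taking the inner product with $w$ gives $qr\equiv0$. Therefore $\langle rg^0/\Theta\rangle\ge\langle r/\Theta\rangle\ge1/T_*$.

Otherwise, by Step 1, at least $2^{-m}s$ groups contain a point $x$ with $\langle j\theta(x)\rangle>\eta$ for $1\le j\le T$. In such a group, fix all entries of $U$ except the one in row $x$. At most one of its $T$ values brings the corresponding entry of $U^TE\theta$ within $\eta/2$ of an integer. The groups are independent, so $\langle rg^0/\Theta\rangle<\eta/2$ has probability at most $T^{-2^{-m}s}=2^{-2L}$. Sum over $r$ and use \eqref{dual}. With probability at least $1-2^{-L}$ we get $\mu(\Lambda(g^0))\le2(s+1)/\eta$.

\emph{Step 3.} In that event, each residue equals $g^0\cdot z$ for some $z$ with $|z|\le2(s+1)^2/\eta$. By (U), the vector $(g_2,\dots,g_s)$ is within total variation distance $2(s+1)^4\eta=o(1)$ of a uniform vector. We may therefore assume that it is uniform. Put $\eta_n=2^{-4L/n}/3$. If $r\not\equiv0$ has order at most $1/\eta_n$, then $\langle rg_1/\Theta\rangle\ge\eta_n$. For any other $r\not\equiv0$, the probability that $\langle rg_i/\Theta\rangle<\eta_n$ for all $2\le i\le n$ is at most $(3\eta_n)^{n-1}\le2^{-2L}$. Summing over $r$ and $n$ and using \eqref{dual} proves (ii).
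\end{proof}

To find the short combinations we need a fast lattice reduction. Let $r_{\min}(Q)$ be the smallest Gram--Schmidt length of the columns of $Q$. The following lemma is proved in the Appendix.

\begin{lemma}\label{red}
Let $2\le n\le s\le\beta$, with $n$ a power of two. Let $Q\in\Z^{n\times n}$ satisfy $\|Q\|,\|Q^{-1}\|\le2^\beta$, and let $\mu_0\ge\mu(Q\Z^n)$ be given. With $\tO(\ka^3n^2\beta^2)$ bit operations and $\tO(n^2\beta)$ memory, one computes a basis $Q'$ of $Q\Z^n$ such that
\[
\|Q'\|\le(2n)^{Cn}\mu_0,\qquad r_{\min}(Q')\ge\tfrac12r_{\min}(Q),\qquad\|(Q')^{-1}\|\le C4^n/r_{\min}(Q).
\]
Here $C$ depends only on $m$.
\end{lemma}

\begin{lemma}\label{knap}
Suppose that the bounds of Lemma~\ref{V}(ii) hold. With $O(\ka^cD^2)$ bit operations and $O(\ka^cD^{3/2})$ memory, one can build a table with the following property. For any residue $r$ it yields, in $\tO(D^{3/2})$ bit operations, a vector $z(r)\in\Z^s$ with entries of $O(L/s)$ bits such that $\pi(Vz(r))=r$.
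\end{lemma}

\begin{proof}
We first compute $g$. By \eqref{pi} it suffices to know $V^TK^{-1}w$ modulo $2^{4L}$, since the integer entries of $\Theta V^TK^{-1}w$ are smaller than $2^{2L}$. Produce $K^{-1}w$ by Lemma~\ref{lift} in blocks of $s$ digits. Apply $V^T$ to each block, accumulate the result, and discard the block. There are $\tO(s)$ blocks, so the stated bounds hold.

For $n=1,2,4,\dots,s$ we now construct a basis $Q_n$ of $\Lambda_n$, and vectors $z_{n,j}\in\Z^n$ for $0\le j<n$, such that
\[
\sum_{i\le n}g_i(z_{n,j})_i\equiv2^{jL/n},\qquad\|Q_n\|,\ \|Q_n^{-1}\|,\ |z_{n,j}|\le2^{C_2L/n},\qquad r_{\min}(Q_n)\ge\frac1n .
\]
Given these vectors, write a residue $r$ in base $2^{L/n}$ and combine the $z_{n,j}$ with its digits. This solves $\sum_{i\le n}g_iz_i\equiv r$ with entries of $O(L/n)$ bits, at cost $\tO(nL)$. The table consists of the $z_{s,j}$.

Start with $Q_1=\Theta$ and $z_{1,0}=1$. Given stage $n$, solve the congruence for $r=-g_{n+1},\dots,-g_{2n}$, and collect the solutions in a matrix $Y$. Then
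\[
\begin{pmatrix}Q_n&Y\\0&I\end{pmatrix}
\]
is a basis of $\Lambda_{2n}$. This matrix and its inverse have norm $2^{O(L/n)}$, and its Gram--Schmidt lengths are at least $1/n$. Apply Lemma~\ref{red} with $\beta=O(L/n)$ and with $\mu_0$ from Lemma~\ref{V}(ii). This gives $Q_{2n}$ at cost $\tO(\ka^3L^2)$.

Next use stage $n$ to solve the congruence for the $2n$ new powers of two, and pad the solutions with zeros. For each solution $z$, compute an integer vector $y$ with $|y-Q_{2n}^{-1}z|_\infty\le1$, and replace $z$ by $z-Q_{2n}y$. A QR factorization with $O(L/n)$ bits does this for all $z$ at cost $\tO(n^2L)$. The new vectors have norm at most $2n\|Q_{2n}\|$.

The output bounds of Lemma~\ref{red} do not depend on $\beta$, and $n\log(2n)\ls L/n$. So one constant $C_2$ serves at all stages. There are $\log_2s$ stages, and each uses $\tO(sL)$ memory.
\end{proof}

\subsection{The solve stage}

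Put $\beta=L/s$, $z_0=e_1$, and $z_j=z(2^{\beta j})$ for $1\le j\le2s$. These vectors are computed and stored during the setup. Choose $t_0\ge\beta$ with $t_0=O(\ka s\log D)$, such that $|w|\le2^{t_0}$ and $|Vz(r)|\le2^{t_0}$ for all $r$. Let $t=4t_0$. Since $m\ge4$, we have $t=o(L)$.

\begin{algorithm}[Solution of $Ax=b$ for $b\in\Z^D$]\label{alg1}\

\noindent\textbf{Step 1.} Find the class of the source.
\begin{enumerate}
\item Compute $v=K^{-1}b\bmod2^t$ and $V^Tv$.
\item For $0\le j<2s$, let $a_j$ be the residue of least absolute value of $(2^\beta z_j-z_{j+1})\cdot V^Tv$ modulo $2^t$.
\item Round $\Theta\sum_j2^{-\beta(j+1)}a_j$ to the nearest integer, and multiply by $a^{-1}$ modulo $\Theta$. Call the result $r$.
\end{enumerate}
\textbf{Step 2.} Correct the source and solve.
\begin{enumerate}
\item Compute $b'=2^tb-Vz(2^tr)$.
\item Compute $v'=K^{-1}b'\bmod2^{2t}$, with residues of least absolute value.
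\item Output $x=2S\,2^{-t}v'$, rounded to $O(\log D)$ binary places.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{alg}
Assume \eqref{H3}. The setup of this section takes $O(\ka^cD^2)$ bit operations, and Algorithm~\ref{alg1} takes $O(\ka^cD^{3/2})$. Both use $O(\ka^cD^{3/2})$ bits of memory. With probability at least $1/2$ over the setup,
\[
|x-A^{-1}b|\le D^{-C_0}\qquad\text{for all }b\in\Z^D\text{ with }|b|\le D^{C_0}.
\]
\end{theorem}

\begin{proof}
The events of Lemmas~\ref{cyc}--\ref{V} hold together with probability at least $1/2$. The costs then follow from Lemmas~\ref{lift}, \ref{gen}, \ref{V} and \ref{knap}. We abort any run that breaks down or exceeds these costs.

Let $y_j=Vz_j$. Then $y_0=w$, $|y_j|\le2^{t_0}$ and $\pi(y_j)=2^{\beta j}$. Hence $p_j=K^{-1}(2^\beta y_j-y_{j+1})$ is an integer vector. Since $K$ is symmetric,
\[
a_j\equiv Kp_j\cdot v\equiv p_j\cdot b\pmod{2^t}.
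\]
As $K\ge I$ and $|b|\le2^{t_0}$, we have $|p_j\cdot b|\le2^{3t_0+1}<2^{t-1}$. Therefore $a_j=p_j\cdot b$, and the sum in Step 1 telescopes:
\[
\Theta\sum_{j<2s}2^{-\beta(j+1)}a_j=\Theta\,b^TK^{-1}w-\Theta\,2^{-2L}\,b^TK^{-1}y_{2s}.
\]
The first term on the right is an integer. The second has modulus at most $2^{2t_0-L}<1/2$. By \eqref{pi}, $r=\pi(b)$.

It follows that $\pi(b')=0$, so $K^{-1}b'$ is an integer vector. Its norm is at most $|b'|<2^{2t-1}$, so it equals $v'$. Thus $|2^{-t}v'-K^{-1}b|\le2^{t_0-t}$. Together with \eqref{K}, this proves the error bound.
\end{proof}

\section{The direct solver}\label{sec4}

The sets $X_P$ and $Y_P$ lie within $O(\de)$ of a fixed smooth surface and six planes. They therefore satisfy the hypothesis of Lemma~\ref{fly} with $\gamma=2$. Insert the resulting factorizations into (a) and (b), and round the interpolation weights to $O(\log k)$ bits. This gives a matrix $\widetilde W$ with dyadic entries such that
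\begin{equation}\label{Wt}
\|\widetilde W-W\|\ls k^c\la^{-p}.
\end{equation}
Both $\widetilde W$ and its adjoint can be applied exactly to vectors with $O(\log k)$-bit entries in $O(\la^ck^2)$ bit operations. Lemma~\ref{vol} gives a vector $\tilde b$, with a fixed number $O(\log k)$ of binary places, such that $|\tilde b-b|\ls k^c\la^{-p}$.

Let $\sigma$ be a power of two in $[\la^{-p},2\la^{-p}]$. We replace \eqref{skel} by
\begin{equation}\label{normal}
(\widetilde W^*\widetilde W+\sigma^2I)\hat g=-\widetilde W^*\tilde b .
\end{equation}
Separate real and imaginary parts, multiply by a power of two, and append an identity block. Then \eqref{normal} becomes an integer system whose matrix $A$ satisfies \eqref{H3}, with $k^2\le D\ls\la^ck^2$. We take $C_0$ so large that the right-hand side has norm at most $D^{C_0}$ and $\|A\|D^{-C_0}\le\sigma$.

\begin{algorithm}[Source transfer direct solver]\label{alg2}\

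\noindent\textbf{Setup.} Construct $\widetilde W$. Run the setup of Section~\ref{sec3} for $A$ independently $\lceil M\log_2k\rceil$ times.

\noindent\textbf{Solve.} Given $f$:
\begin{enumerate}
\item Compute the grid values of the $w_P$, and $\tilde b$, by Lemma~\ref{vol}.
\item Apply Algorithm~\ref{alg1} to \eqref{normal} with each table. Let $g$ be an answer with the smallest residual.
\item For $P\ne P_\infty$, evaluate \eqref{ansatz} at the grid points of $P$ by Lemma~\ref{fly} with $\gamma=3$.
\item On $P\cap\Omega_j$, where $j$ is the type of $P$, let $u_h$ be the piecewise polynomial that interpolates these values on nearest blocks of $p^3$ grid points within each cell.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{main}
Fix the medium, $M\ge1$ and $\eps>0$. There are $m$, $p$, $q$ and $k_0$ such that Algorithm~\ref{alg2} has the following properties for every $k\ge k_0$.
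\begin{enumerate}
\item[(i)] The setup takes $O(k^{4+\eps})$ bit operations.
\item[(ii)] Each solve is deterministic and takes $O(k^{3+\eps})$ bit operations.
\item[(iii)] Both stages use $O(k^{3+\eps})$ bits of memory, including workspace.
\item[(iv)] If \eqref{H1} holds at this $k$, then with probability at least $1-k^{-M}$ over the setup,
\[
\|u-u_h\|_{L^\infty(\Omega\cap B_1)}\le k^{-M}
\]
simultaneously for all sources satisfying \eqref{H2}.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\la,\ka\ls k^{c/m}$ and $D\ls k^{2+c/m}$. By Lemmas~\ref{fly} and \ref{vol} and Theorem~\ref{alg}, the setup costs $O(k^{4+c/m})$, while the solve cost and the memory are $O(k^{3+c/m})$. Choose $m\ge c/\eps$. This proves (i)--(iii) for every fixed $p$.

Let $q=p+2$. With probability at least $1-k^{-M}$, one of the tables satisfies the error bound of Theorem~\ref{alg}. The residual selected in Step 2 is then at most $\|A\|D^{-C_0}\le\sigma$. Since $A\ge I$, we get $|g-\hat g|\le\sigma$.

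The vector $\hat g$ minimizes $|\widetilde Wg'+\tilde b|^2+\sigma^2|g'|^2$ over all $g'$. Compare it with the vector $g^*$ of Lemma~\ref{cons}, and use \eqref{Wt}. This gives
\[
|\widetilde W\hat g+\tilde b|+\sigma|\hat g|\ls k^c\la^{-p}\cs .
\]
Hence $|g|\ls k^c\cs$, and \eqref{Wt} again gives $|Wg+b|\ls k^c\la^{-p}\cs$. By Lemma~\ref{stab}, the error of each $v_P$ is $O(k^c\la^{-p}\cs^2)$. By Lemmas~\ref{fly} and \ref{vol} and by \eqref{vP}, evaluation and interpolation add an error $O(k^c\la^{-p}(1+|g|))$. Altogether,
\[
\|u-u_h\|_{L^\infty(\Omega\cap B_1)}\ls k^{c+2M-p/m}.
\]
Since $c$ is absolute, we may choose $p\ge m(c+3M+1)$. This proves (iv).
\end{proof}

\begin{remark}
(i) For $M>2$, the exponent $3$ of the solve stage cannot be lowered. Suppose that it evaluates the source $f=0$ at only $o(k^3)$ points. Then it misses a ball of radius $1/k$ in some $\Omega_j\cap B_{1/2}$. Let $\varphi$ be a scaled bump function of height one in this ball. A small fixed multiple of $k^{-2}\cL_j\varphi$ satisfies \eqref{H2} and produces the same output as $f=0$, but its solution has size comparable to $k^{-2}$.

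(ii) With at least $k=N^{1/3}$ sources, the cost per source is $O(N^{1+\eps})$ even when the setup is included. A full set of scattering data involves about $k^2$ sources.

(iii) Trapping enters only through \eqref{H1}. The exponent $M$ affects the constants and the number of derivatives required of $f$, but not the exponents of the cost. The error bound does not cover wavenumbers at which $\cs$ is exponentially large, nor edges or rough coefficients.

(iv) The constants grow quickly with $1/\eps$ and $M$, and the method has not been implemented. We make no claim that it competes with sweeping methods at the problem sizes in use today.
\end{remark}

\appendix
\section{The proof of Lemma~\ref{red}}

The algorithm is a recursive block form of the LLL algorithm \cite{LLL}, in the manner of \cite{Schnorr,NS,EKF}. We measure a block by a sum of small powers of its Gram--Schmidt lengths, in place of its determinant. This controls the longest basis vector.

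\begin{proof}
Let $r_1,\dots,r_n$ be the Gram--Schmidt lengths of the current basis. They form the diagonal of its triangular factor $R$. The basis is size-reduced if $|R_{ij}|\le R_{ii}/2$ for $i<j$. We always have $r_n\le\mu_0$, because one of any $n$ independent lattice vectors lies outside the span of the first $n-1$ basis vectors. We first argue in exact arithmetic.

\emph{Swaps.} When $r_i>2r_{i+1}$, a swap size-reduces column $i+1$ by column $i$ and exchanges the two. The new length $r_i'$ satisfies
\[
r_{i+1}^2\le(r_i')^2\le r_{i+1}^2+r_i^2/4\le r_i^2/2,
\]
and $r_i'r_{i+1}'=r_ir_{i+1}$. So both new lengths lie in $[r_{i+1},r_i]$. Thus $r_{\min}$ never decreases, and all lengths stay in $[2^{-\beta},2^\beta]$. Each swap lowers $\sum_i(n-i)\log_2r_i$ by at least $1/2$, so there are $O(n^2\beta)$ swaps in all.

\emph{Weights.} Let $n_j=\min(\ka^j,n)$ for $0\le j\le l$, where $l\le m$ is the first index with $n_l=n$. Put $\alpha=1/(2^ln)$ and $\gamma_j=2^jn_j\alpha\le1$. For a threshold $\theta\ge2\mu_0$, define
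\[
u_i=1+(r_i/\theta)^\alpha\quad(i\le n),\qquad u_i=2\quad(i>n).
\]
For $i\le n$, the weight is a convex increasing function of $\log r_i$. So a swap increases neither $u_i$ nor $u_i+u_{i+1}$, and no partial sum $u_1+\dots+u_i$ ever increases while $\theta$ is fixed.

A $j$-block is an index set $\{an_j+1,\dots,(a+1)n_j\}$. A $j$-pair consists of two consecutive $j$-blocks, the first of which lies in $\{1,\dots,n\}$. Its \emph{excess} is $\ln(U/U')$, where $U$ and $U'$ are the total weights of the first and second block.

\emph{Balancing.} We define a procedure that leaves a $j$-pair with excess at most $\gamma_j$. The $0$-pair $(n,n+1)$ always has excess at most zero, since $r_n\le\theta$. For any other $0$-pair, swap until $r_i\le2r_{i+1}$. Then $u_i/u_{i+1}\le2^\alpha\le e^{\gamma_0}$.

For $j\ge1$, as long as the pair contains a $(j-1)$-pair of excess greater than $2\gamma_{j-1}$, balance that smaller pair. At the end, each $(j-1)$-block of the first half weighs at most $\exp(2\gamma_{j-1}n_j/n_{j-1})=e^{\gamma_j}$ times the corresponding block of the second half. So the excess is at most $\gamma_j$.

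\emph{Rounds.} A round balances the single $l$-pair. Afterwards $\sum_{i\le n}u_i\le2en<6n$. Start with $\theta=\max(2^{\beta+1},2\mu_0)$. Between rounds replace $\theta$ by $\max(2^{-1/\alpha}\theta,2\mu_0)$, which at most doubles each weight. Stop after a round with $\theta=2\mu_0$. Since $\mu_0\ge1$, there are $O(\beta/n)$ rounds. The total weight is always at most $12n$, and at the end
\begin{equation}\label{final}
r_i\le2\mu_0(6n)^{1/\alpha},\qquad1\le i\le n .
\end{equation}

Consider a call on a $j$-pair with $j<l$. It starts with excess greater than $2\gamma_j$, ends with excess at most $\gamma_j$, and does not increase $U+U'$, which is at least $2n_j$. The function $e^x/(1+e^x)$ has derivative greater than $1/10$ on $[0,2]$. So $U$ falls by more than $\gamma_jn_j/5\ge\alpha n_j^2/5$, and so does the partial sum that ends with the first block. This proves termination. Since there are $n/n_j$ such pairs, one round makes $O(n^3/n_j^3)$ calls at level $j$.

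Each call receives the relevant diagonal block of its caller's size-reduced triangular matrix, and returns a unimodular matrix. The caller multiplies by this matrix, triangularizes, size-reduces, and updates its own unimodular matrix. For a call at level $j$ this takes $O(n_{j+1}^3)=O(\ka^3n_j^3)$ arithmetic operations. A swap takes $O(1)$ operations on a $2\times2$ block. The total over all rounds is $O(\ka^3n^2\beta)$ arithmetic operations.

\emph{Precision.} Keep the unimodular matrices exactly, and the triangular matrices to $C'\beta$ binary places, with $C'$ large. A size-reduced triangular matrix satisfies
\begin{equation}\label{sr}
\|R\|\le n\max_ir_i,\qquad\|R^{-1}\|\le n(3/2)^n/\min_ir_i .
\end{equation}
Both bounds are $2^{O(\beta)}$. Size reduction is done exactly, column by column, using columns that are already reduced. It lengthens intermediate numbers by only $O(n+\beta)$ bits.

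Householder triangularization of a matrix $X$ with unit roundoff $\mathsf u$ returns the exact triangular factor of some $X+X'$, where $\|X'\|\le n^{O(1)}\mathsf u\|X\|$ \cite[Theorem 19.4]{Higham}. Consider the first $\beta^7$ steps of the algorithm. By induction on these steps, the triangular matrix of each active call has the form $FR_{\rm in}U_0$. Here $R_{\rm in}$ is its input, $U_0$ is its unimodular matrix, and the singular values of $F$ are within $2^{-C'\beta/2}$ of one. By \eqref{sr}, $U_0$ and its inverse have norm $2^{O(\beta)}$. The matrices to be triangularized therefore have condition number $2^{O(\beta)}$, which continues the induction for large $C'$.

Multiplication by $F$ changes Gram--Schmidt lengths by factors between its extreme singular values. So over all these steps, rounding changes the lengths and weights by a relative amount at most $2^{-\beta}$. We also evaluate the weights to this accuracy. This is negligible compared with $\alpha$. The estimates $r_n\le\theta$, $2e<6$ and the derivative bound $1/10$ have room to spare, so the operation count and \eqref{final} remain valid. In particular, the algorithm ends within $O(\ka^3n^2\beta)<\beta^7$ steps.

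Finally, multiply $Q$ by the accumulated unimodular matrix to obtain $Q'$. It differs from the last size-reduced triangular matrix by a factor whose singular values are close to one. The three bounds now follow from \eqref{final}, \eqref{sr} and the monotonicity of $r_{\min}$. Each arithmetic operation costs $\tO(\beta)$, and the active calls hold $O(n^2)$ numbers.
\end{proof}

\end{document}
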